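\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PW}{\mathrm{PW}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
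\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\res}{res}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Fundamental Principle for Symmetric Spaces]{The Paley--Wiener Theorem on Subvarieties and the Fundamental Principle for Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Ehrenpreis' fundamental principle for riemannian symmetric spaces of noncompact type. In any rank and on any homogeneous vector bundle, every smooth solution of an invariant system of linear differential equations is a Poisson integral of plane wave solutions over the characteristic variety, with hyperfunction boundary values. This extends the Helgason conjecture from Harish-Chandra modules to all finitely generated $(\fg,K)$--modules. Dually, we obtain a Paley--Wiener extension theorem from algebraic subvarieties without a $K$--finiteness assumption.
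\end{abstract}
\maketitle

\section*{Introduction}

\noindent
Let $X=G/K$ be a riemannian symmetric space of noncompact type, with $G$ linear, and write $g=n(g)a(g)k(g)$ according to $G=NAK$. A \emph{plane wave} is a section of a homogeneous vector bundle that is constant along the orbits of $N$ or, more generally, polynomial along them. On plane waves an invariant system of differential equations becomes a system with constant coefficients on $A$. Rotating plane wave solutions by $K$ and superposing them gives further solutions. We prove that every solution arises in this way.

For a system of scalar equations the result reads as follows. There are algebraic varieties $Y_j\subset\fa_\C^*$ and differential operators $\partial_j$ with polynomial coefficients, finite in number and depending only on the system, such that every smooth solution on $X$ has the form
\[
u(gK)=\sum_j\int_K\int_{Y_j}\partial_j(\lambda,\partial_\lambda)\,a(kg)^{\lambda+\rho}\,dm_j(k,\lambda).
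\]
Here $m_j$ is a hyperfunction on $K$ whose values are rapidly decreasing measures on $Y_j$. The formula is read one $K$--type at a time. Each $K$--type contributes an absolutely convergent integral, and the resulting series converges in $C^\infty(X)$. We do not assert that the sum and the integrals converge absolutely together. For the general statements see Theorem \ref{th-FP}, Corollary \ref{co-integral} and Theorem \ref{th-restriction}.

Two extreme cases are classical. For flat spaces this is the fundamental principle of Ehrenpreis \cite{E} and Palamodov \cite{Pa}. For joint eigenfunctions, where the $Y_j$ are points, it is the conjecture of Helgason \cite{He}. That conjecture was proved in \cite{K6} and extended to all Harish-Chandra modules by Schmid \cite{S} and Kashiwara--Schmid \cite{KS,Ka}. Both cases are used in our proof. Oshima, Saburi and Wakayama \cite{OSW1} announced a fundamental principle for scalar systems on $X$. Their paper \cite{OSW2} treats solvability of a single equation and defers the principle to a sequel which, to our knowledge, has not appeared. Olbrich and Palmirotta \cite{OP} studied the related division problem for vector bundles. They solved it for the hyperbolic plane, and they isolated the main difficulty, which is uniformity in the $K$--type.

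Our starting point is the work of \'Olafsson and Wolf \cite{OW}. In order to pass to limits of symmetric spaces, they combine theorems of Cowling \cite{Co} and Ra\"{\i}s \cite{Ra} to extend invariant Paley--Wiener functions from a linear subspace of $\fa_\C^*$. The fundamental principle is dual to the same extension problem for an arbitrary subvariety and for all $K$--types at once.

In Section \ref{sec1} we construct partitions of unity by Paley--Wiener functions with many prescribed zeros. The use of multipliers that depend on the $K$--type comes from Gimperlein, Kr\"otz, Kuit and Schlichtkrull \cite{GKKS}, who interpolate at one spectral parameter. We treat all parameters together by means of Skoda's division theorem.

In Section \ref{sec2} we define invariant systems, plane waves and the Poisson transform. In Section \ref{sec3} we put Arthur's Paley--Wiener theorem in a form suited to commutative algebra.

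Section \ref{sec4} contains the algebraic part of the argument. Theorem \ref{th-bfunction} says that, on each $K$--type, restriction to a Levi subgroup is invertible up to a product of translates of one polynomial. The proof combines a slice argument of Luna type with the shift by finite dimensional representations that Vogan and Wallach \cite{VW} used for intertwining operators.

In Section \ref{sec5} we show that, up to an ideal of finite codimension, solutions decompose along proper parabolic subgroups. In Section \ref{sec6} we remove that ideal and prove the fundamental principle by induction. Finally, Section \ref{sec7} gives the integral formula and the extension theorem.

\section{Division and Partitions of Unity in Paley--Wiener Spaces}\label{sec1}

\noindent
Let $E$ be a Euclidean space of dimension $r$ and $S$ the algebra of polynomials on $E^*_\C$. For $R>0$ let $\PW_R$ be the space of entire functions on $E^*_\C$ such that
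\[
|F(\nu)|\le C(1+|\nu|)^se^{R|\Re\nu|}\qquad\text{for some } C,s.
\]
Recall that if $F\in\PW_R$, $0\ne q\in S$ and $F/q$ is entire, then $F/q\in\PW_R$. Let $W$ be a finite reflection group on $E$, and put $Z=S^W$ and $\cA_R=\PW_R^W$. For an ideal $I\subset Z$ of finite codimension, Taylor expansion gives a map $\cA_R\to Z/I$. The first assertion below is Ra\"{\i}s' theorem for distributions.

\begin{lemma}\label{le-flat}
{\rm (1)} $\PW_R=S\otimes_Z\cA_R$.

{\rm (2)} $\cA_R$ is flat over $Z$. If $C$ is a finitely generated $Z$--module, then $\cA_R\otimes_ZC\to\prod_IC/IC$ is injective, where $I$ runs over the ideals of finite codimension.
\end{lemma}

\begin{proof}
Let $\varpi$ be the product of linear forms defining the reflecting hyperplanes, and set $\partial F=\varpi^{-1}\sum_w\det(w)F\circ w$. The $Z$--module $S$ is free and the pairing $\partial(fg)$ on it is perfect. If $p_i,p_i^*$ are dual bases, every entire $F$ has the unique expansion $F=\sum p_i\,\partial(p_i^*F)$ with invariant coefficients. Since $\partial$ preserves $\PW_R$, this proves (1).

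For (2) first let $W$ be trivial. Let $D$ be a polynomial matrix, and let $F$ be a vector with entries in $\PW_R$ which at each point is in the image of $D$ on formal power series. By Cartan's Theorem B, $F=DF_1$ with $F_1$ entire. By H\"ormander's division theorem with bounds \cite[Theorem 7.6.11]{Ho}, we can take the entries of $F_1$ in $\PW_R$. Applied to a presentation of $C$ this gives injectivity. Applied to a matrix of syzygies it gives flatness. For general $W$, note that $\cA_R\otimes_ZC$ is naturally a direct summand of $\PW_R\otimes_S(S\otimes_ZC)$.
\end{proof}

\begin{lemma}\label{le-corona}
There is $c=c(r)$, and for each $T\ge1$ there are $T'$ and $C$, with the following property. Let $B\ge1$, and let $g_\zeta$, $\zeta\in E_\C^*$, be entire functions with
\[
g_\zeta(\zeta)=1,\qquad |g_\zeta(\nu)|\le Be^{T|\Re(\nu-\zeta)|}.
\]
Then there are points $\zeta_l$ and entire functions $h_l$ such that $\sum_l h_lg_{\zeta_l}=1$, the series converges absolutely and locally uniformly, and
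\[
\sum_l|h_lg_{\zeta_l}|(\nu)\le CB^c(1+|\nu|)^{T'}e^{T'|\Re\nu|}.
\]
\end{lemma}

\begin{proof}
By the Schwarz lemma $|g_\zeta|\ge\frac12$ within distance $\delta=(4Be^T)^{-1}$ of $\zeta$. Let the $\zeta_l$ form a cubic lattice of covering radius $\delta$, and put
\[
G_l=(1+|\zeta_l|)^{-r-1}e^{-T|\Re\zeta_l|}g_{\zeta_l}.
\]
The $\ell^2$ norm of $G=(G_l)$ satisfies
\[
C^{-1}(1+|\nu|)^{-r-1}e^{-T|\Re\nu|}\le|G(\nu)|\le CB^{r+1}e^{T|\Re\nu|}.
\]
Skoda's theorem \cite[Th\'eor\`eme 1]{Sk} applies to sequences of generators. For a plurisubharmonic $\varphi$ it gives entire functions $H_l$ with $\sum H_lG_l=1$ and
\[
\int|H|^2|G|^{-4r}e^{-\varphi}\le2\int|G|^{-4r-2}e^{-\varphi},
\]
provided the right side is finite. Take $\varphi=T''(|\Re\nu|+\log(1+|\nu|^2))$, with $T''$ large in terms of $T$ and $r$. Then the right side is bounded independently of $B$. The mean value inequality gives a pointwise bound for $|H|$, and the lemma follows from $\sum|H_lG_l|\le|H|\,|G|$.
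\end{proof}

For $0\ne b\in S$ let $b^\circ$ be the homogeneous part of highest degree. Let $\omega\in E^*_\C$. We say that $(b,\omega)$ is \emph{adapted} to $\zeta$ if $b^\circ$ has no zero on the segment $[\zeta,\omega]$. This condition is open in $\zeta$, and it is unchanged when $\zeta$ is multiplied by a positive number.

\begin{theorem}\label{th-partition}
Let $(b_j,\omega_j)$ be finitely many pairs, each adapted to some point, such that every $\zeta\neq0$ has a pair adapted to it. Put
\[
q_{j,n}(\nu)=\prod_{0\le i<n}b_j(\nu+i\omega_j).
\]
There is an ideal $J\subset S$ of finite codimension with the following property. For $p\in J$ and $\epsilon>0$ there are $T$ and $C$ such that, for every $n$, we can write $p=\sum_j\psi_{j,n}$ with $\psi_{j,n}/q_{j,n}$ entire and
\[
|\psi_{j,n}(\nu)|\le Ce^{\epsilon n}(1+|\nu|)^Te^{T|\Re\nu|}.
\]
\end{theorem}

\begin{proof}
Cover $E^*_\C$ by closed cones $\Gamma_j$ such that $(b_j,\omega_j)$ is adapted to all nonzero points of $\Gamma_j$. By homogeneity and compactness there are $c_0>0$, $R_0$ and $n_0$ such that
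\begin{equation}\label{eq-lower}
|b_j(\zeta+i\omega_j)|\ge c_0(1+|\zeta|+i)^{\deg b_j}
\end{equation}
holds in each of two situations: $\zeta\in\Gamma_j$, $|\zeta|\ge R_0$, $i\ge0$; or $|\zeta|\le R_0$, $i\ge n_0$. Let $J$ be generated by the $q_{j,n_0}$. Its zero set is bounded, so it has finite codimension.

We may assume $n\ge n_0$. If $|\zeta|\ge R_0$, choose $j$ with $\zeta\in\Gamma_j$ and set $f_\zeta=q_{j,n}$. If $|\zeta|<R_0$, set $f_\zeta=\prod_jq_{j,n}/q_{j,n_0}$. With $m=\sum\deg b_j$, Taylor's formula and (\ref{eq-lower}) give
\[
\left|\frac{f_\zeta(\nu)}{f_\zeta(\zeta)}\right|\le\prod_{i=1}^n\Bigl(1+\frac{C_0|\nu-\zeta|}{i}\Bigr)^m .
\]
For $\delta>0$ write $z=(\nu-\zeta)/(\delta n)$ in real orthonormal coordinates, and define
\[
g_\zeta(\nu)=\frac{f_\zeta(\nu)}{f_\zeta(\zeta)}\prod_{l=1}^r\Bigl(\frac{\sinh z_l}{z_l}\Bigr)^{mn}.
\]
Since $|\sinh w/w|\le e^{|\Re w|}\min(1,|w|^{-1})$, we get $|g_\zeta(\nu)|\le Be^{m\sqrt r\,|\Re(\nu-\zeta)|/\delta}$, where
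\[
\log B=m\sum_{i=1}^n\log\Bigl(1+\frac{C_0\sqrt r\,\delta n}{i}\Bigr)\le mn\int_0^1\log\Bigl(1+\frac{C_0\sqrt r\,\delta}{x}\Bigr)dx .
\]
The integral tends to $0$ with $\delta$. So we can fix $\delta$, independent of $n$, with $B^c\le e^{\epsilon n}$.

Apply Lemma \ref{le-corona} and multiply the resulting identity by $p$. A term with $|\zeta_l|\ge R_0$ is divisible by one of the $q_{j,n}$. In the other terms substitute $p=\sum_ja_jq_{j,n_0}$, and note that $q_{j,n_0}g_{\zeta_l}$ is divisible by $q_{j,n}$. Collecting terms according to $j$ gives the $\psi_{j,n}$.
\end{proof}

\section{Symmetric Spaces and Invariant Systems}\label{sec2}

\noindent
From now on $G$ is a linear reductive group of Harish-Chandra class. The case of interest is that of a connected semisimple group, but induction requires the larger class. Let $K$ be a maximal compact subgroup, $\fg=\fk\oplus\fs$ the Cartan decomposition, and $MAN$ a minimal parabolic subgroup. Write $G=G^1\times A_G$, where $A_G$ is the split component. A superscript $1$ refers to $G^1$.

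Let $\ft$ be a Cartan subalgebra of $\fm$, put $\fh=i\ft\oplus\fa$, and let $W$ be the Weyl group of $(\fg_\C,\fh_\C)$. We use Section \ref{sec1} with $E=\fh$, normed by an invariant form. The Harish-Chandra isomorphism identifies the center of $U(\fg)$ with $Z=Z^1\otimes S(\fa_G)$.

Parabolic subgroups $Q=LN_Q$ are always standard. A subscript $L$ refers to $L$, so $K_L=K\cap L$ and $Z\subset Z_L=S(\fh)^{W_L}$.

For $\mu\in\widehat K$ let $|\mu|^2$ be the eigenvalue of the Laplacian of $K$, and let $[\mu]$ denote the isotypic component. Both $\dim\mu$ and the number of $\mu$ of bounded size grow polynomially. If $\mu'\in\widehat{K_L}$ occurs in $\mu$, then $|\mu'|\le|\mu|$.

Consider a family $(f_i)$ in a Fr\'echet space, whose indices have sizes $|i|$, with finitely many below any bound. We call it \emph{subexponential} if $\|f_i\|=O(e^{\epsilon|i|})$ for every continuous seminorm and every $\epsilon>0$. For a Fr\'echet $K$--module $\cF$, let $\cF^{-\omega}$ be the Fr\'echet space of subexponential families $(f_\mu)$ with $f_\mu\in\cF[\mu]$. It contains $\cF$. For a Fr\'echet space $\cF$,
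\[
\cB(K,\cF)=C(K,\cF)^{-\omega}
\]
is the space of $\cF$--valued hyperfunctions on $K$, where $K$ acts by right translation. For a $K_L$--module $\cF$, let $\Ind\cF$ consist of the functions $h:K\to\cF$ with $h(mk)=m\,h(k)$ for $m\in K_L$. These are taken continuous if $\cF$ is topological, and $K$--finite otherwise.

\begin{lemma}\label{le-lift}
{\rm (1)} Subexponential families lift through continuous surjections of Fr\'echet spaces. Hence $\cF\mapsto\cF^{-\omega}$ is exact, and $\cF\mapsto\cB(K,\cF)$ preserves surjections.

{\rm (2)} If a continuous $K_L$--map induces a surjection $\cF_1^{-\omega}\to\cF_2^{-\omega}$, then it induces a surjection $(\Ind\cF_1)^{-\omega}\to(\Ind\cF_2)^{-\omega}$.
\end{lemma}

\begin{proof}
A diagonal argument gives $\epsilon_i\to0$ with $e^{-\epsilon_i|i|}f_i\to0$, and null sequences lift to null sequences. Projection on a $K$--type, and expansion in an orthonormal basis of $L^2(K)[\mu]$, cost only powers of $\dim\mu$. This proves (1).

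For (2), expand $h_\mu$ in such a basis. The coefficients form a subexponential family in $\cF_2$, and they involve only $K_L$--types of size at most $|\mu|$. Lift them to a subexponential family in $\cF_1^{-\omega}$ and discard the $K_L$--types of size greater than $|\mu|$. What remains is a subexponential family in $\cF_1$. Reassemble it and average over $K_L$.
\end{proof}

By a \emph{module} we mean a finitely generated $(\fg,K)$--module, unless stated otherwise. Modules are noetherian, and their isotypic components are finitely generated over $Z$. For a finite dimensional unitary representation $(\tau,F_\tau)$ of $K$ we have the \emph{standard} projective module $P_\tau=U(\fg)\otimes_{U(\fk)}F_\tau$. For any module $V$ put
\[
\cE(V)=\Hom_{\fg,K}(V,C^\infty(G)).
\]
Here $(\fg,K)$ acts on $C^\infty(G)$ from the right, so $\cE(V)$ is a Fr\'echet $G$--module under left translation.

The space $\cE(P_\tau)$ consists of the smooth sections of $G\times_KF_\tau^*$. The invariant differential operators between such bundles are exactly the maps $D^*$ induced by homomorphisms $D:P'\to P$ of standard modules, and $\ker D^*=\cE(\coker D)$. Thus the $\cE(V)$ are precisely the solution spaces of invariant systems. We call $V$ \emph{scalar} if it has such a presentation in which $P$ and $P'$ are sums of copies of $P_1$, where $1$ is the trivial $K$--type.

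The \emph{plane wave solutions} of order $d$ are
\[
\cE_d(V)=\{h\in\cE(V)\mid \fn^dh=0\},
\]
where $\fn^d\subset U(\fn)$ is spanned by products of $d$ elements. Restriction to $A$ is a topological isomorphism
\begin{equation}\label{eq-plane}
\cE_d(V)\cong\Hom_\fa(V/\fn^dV,C^\infty(A)).
\end{equation}
Its inverse sends $h_0$ to $h(v)(ank)=h_0(n\cdot[kv])(a)$, where $N$ acts on $V/\fn^dV$ by exponentiation. Since $V/\fn^dV$ is finitely generated over $S(\fa)$, the right side of (\ref{eq-plane}) is the solution space of a system with constant coefficients.

Put $V_Q=V/\fn_QV\otimes\C_{-\rho_Q}$. This is an $(\fl,K_L)$--module, and $(P_\tau)_Q$ is the standard module for $L$ attached to $\tau|_{K_L}$. The map $h\mapsto e^{-\rho_Q}h|_L$ identifies
\[
\cE(V)^{N_Q}=\cE_L(V_Q).
\]
Under this identification, plane waves of order $d$ for $L$ are plane waves of order $d$ for $G$.

The \emph{Poisson transform} of a continuous function $h:K\to\cE(V)$ is
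\[
\cP h=\int_Kk^{-1}\cdot h(k)\,dk .
\]
It is continuous and $K$--equivariant, and it commutes with the operators $D^*$. Applied to each $K$--type, it defines $\cP:\cB(K,\cE(V))\to\cE(V)^{-\omega}$.

\section{The Fourier Transform on a Single $K$--type}\label{sec3}

\noindent
Let $P=P_\tau$. The dual $\cE'(P)$ of $\cE(P)$ consists of compactly supported distributional sections. Let $\cE'_R(P)$ be the subspace of those supported in the closed ball of radius $R$ about the origin. We identify $P$ with the distributions supported at the origin, by $\langle v,u\rangle=u(v)(e)$.

For $\xi\in F_\tau^*$ and $\lambda\in\fa^*_\C$, define $e_{\lambda,\xi}\in\cE(P)$ by $e_{\lambda,\xi}(v)(nak)=a^{\lambda+\rho}\xi(\tau(k)v)$ for $v\in F_\tau$. The Fourier transform of $w\in\cE'(P)$ is given by
\[
\xi\bigl(\widehat w(\lambda)(k)\bigr)=\langle kw,e_{\lambda,\xi}\rangle .
\]
Thus $\widehat w(\lambda)$ lies in $H_\tau=L^2\text{-}\Ind_M^KF_\tau$. The map $w\mapsto\widehat w(\lambda)$ is $G$--equivariant into a sum of principal series $\pi_{\sigma,\lambda}$, where $\sigma\in\widehat M$ occurs in $\tau$.

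Fix a representative $\nu_\sigma\in(i\ft)^*$ of the infinitesimal character of each $\sigma$. A function $\psi$ on $\fh^*_\C$ acts on $H_\tau$--valued functions of $\lambda$ by multiplying the $\sigma$--component by $\psi(\nu_\sigma+\lambda)$. This extends the action of $Z$.

We use Arthur's theorem \cite{A} in the form for distributions proved in \cite[\S4]{BS}. \emph{The Fourier transform maps $\cE'_R(P)[\mu]$ bijectively onto the space of $H_\tau[\mu]$--valued functions of class $\PW_R$ on $\fa^*_\C$ that satisfy the Arthur--Campoli relations.} These relations are the finite linear combinations of Taylor coefficients that vanish on the transforms of $(gv)_\mu$ for all $g\in G$ and $v\in F_\tau$.

\begin{proposition}\label{pr-Ktype}
There is an isomorphism $\cA_R\otimes_ZP[\mu]\cong\cE'_R(P)[\mu]$, natural in $P$, under which $\gamma\otimes x$ has Fourier transform $\gamma\widehat x$.
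\end{proposition}

\begin{proof}
Let $C$ be the space of $H_\tau[\mu]$--valued polynomials on $\fa_\C^*$. It is a finitely generated $Z$--module containing $P[\mu]$. By Lemma \ref{le-flat}, $\cA_R\otimes_ZC=\PW_R\otimes_SC$ embeds in the space of $H_\tau[\mu]$--valued functions of class $\PW_R$. It is the whole space, because a function on $\nu_\sigma+\fa_\C^*$ can be extended so as to be constant in the $\ft$--directions.

Apply Lemma \ref{le-flat}(2) to $C/P[\mu]$. It shows that $\cA_R\otimes_ZP[\mu]$ is the subspace annihilated by all combinations of Taylor coefficients that vanish on $P[\mu]$. Such a combination, evaluated on $(gv)_\mu$, is an analytic function of $g$. That function is zero exactly when all its derivatives along $K$ are zero, which means that the combination vanishes on $P[\mu]$. So these combinations are the Arthur--Campoli relations.

Finally, a homomorphism of standard modules acts on Fourier transforms by a polynomial family of $M$--maps, and these commute with $\cA_R$.
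\end{proof}

Put
\[
\|w\|_s=\sup_{\lambda\in i\fa^*}(1+|\lambda|)^{-s}\|\widehat w(\lambda)\|.
\]
A bounded subset of $\cE'(P)$ is equicontinuous. Hence it lies in some $\cE'_R(P)$ and is bounded in some $\|\cdot\|_s$. The converse holds up to a polynomial loss.

\begin{lemma}\label{le-bounded}
For all $R$ and $s\ge0$ there is an $a$ such that the set of all $(1+|\mu|)^{-a}w$, with $\mu\in\widehat K$, $w\in\cE'_R(P)[\mu]$ and $\|w\|_s\le1$, is bounded in $\cE'(P)$.
\end{lemma}

\begin{proof}
The Phragm\'en--Lindel\"of theorem gives $\|\widehat w(\lambda)\|\le C(1+|\lambda|)^se^{R|\Re\lambda|}$, with $C$ independent of $w$ and $\mu$.

By Harish-Chandra's Plancherel theorem \cite[Ch.~13]{W}, the spectrum of the bundle is carried by finitely many series $\pi=\Ind_Q^G(\delta\otimes e^\lambda)$. Here $\delta$ is in the discrete series of $L^1$, $\lambda\in i\fa_L^*$, and the density is polynomially bounded.

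Embed $\delta$ in a principal series of $L^1$, with parameter $\lambda_\delta$. By the Casselman--Wallach theorem \cite[Ch.~11]{W}, this is a topological embedding on smooth vectors. So the norm of $\delta$ is dominated by a $K_L$--Sobolev norm of the principal series. Inducing to $G$, we find that the operator $\pi(w):\Hom_K(F_\tau,\pi)\to\pi[\mu]$ satisfies
\[
\|\pi(w)\|\le C(1+|\mu|)^a\|\widehat w(\lambda_\delta+\lambda)\|\le C'(1+|\mu|)^a(1+|\lambda|)^s .
\]
The Casimir operator is elliptic on the bundle and acts on $\pi$ by $c_\delta-|\lambda|^2$. Hence $(1+|\mu|)^{-a}w$ stays bounded in a fixed Sobolev space of negative order. Its support stays in a fixed ball, and the lemma follows.
\end{proof}

\section{Restriction to Levi Subgroups}\label{sec4}

\noindent
Order $\C$ lexicographically, real part first. Call $\zeta\in\fa^*_\C$ \emph{dominant} if $\langle\zeta,\alpha\rangle\ge0$ for all positive restricted roots $\alpha$. Each orbit of $W_\fa=N_K(\fa)/M$ contains exactly one dominant point, and that point is also dominant for a compatible system of positive roots of $\fh$. This has two consequences.
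\begin{itemize}
\item[(W1)] Points of $\fa^*_\C$ that are conjugate under $W$ are conjugate under $W_\fa$.
\item[(W2)] If $w\in W$ preserves $\fa$, then $w\in W(\fm_\C,\ft_\C)\Ad(k)$ for some $k\in K$ normalizing $\fa$ and $\ft$.
\end{itemize}
To obtain (W2), apply (W1) to a regular point of $\fa$.

Fix a standard module $P=P_\tau$ and a proper parabolic subgroup $Q$. Let $I=\Ind P_Q$, with the $(\fg,K)$--action of normalized parabolic induction. It need not be finitely generated. The algebra $Z_L$ acts on $I$ through the values, and this extends the action of $Z$. The map $\eta:P\to I$ given by $\eta(x)(k)=[kx]$ is a $(\fg,K)$--homomorphism. We extend it to a $Z_L$--linear map
\[
\widetilde\eta:Z_L\otimes_ZP\longrightarrow I .
\]

\begin{lemma}\label{le-linear}
Let a compact connected group $K_0$ act locally finitely on a commutative algebra $B$. Suppose $B$ is generated by a finite dimensional stable subspace $B_1$ containing $1$, and let $F$ be a finite dimensional $K_0$--module. There is a $C$ such that
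\[
(B\otimes F)[\mu]\subset B^{K_0}B_1^n\otimes F\qquad\text{for } n\ge C(1+|\mu|).
\]
\end{lemma}

\begin{proof}
Let $U$ be a maximal unipotent subgroup of the complexification of $K_0$. By the theorem of Had\v ziev and Grosshans \cite{Gr}, $B^U$ is generated by finitely many weight vectors $a_i$, and $(B\otimes F)^U$ is generated over it by finitely many weight vectors $v$. So a highest weight vector of type $\mu$ is a combination of terms $a^\alpha v$, where the weight $\Lambda\alpha$ of the monomial $a^\alpha$ has norm $O(1+|\mu|)$.

The polyhedron $\{x\ge0\mid\Lambda x=\Lambda\alpha\}$ is the sum of the convex hull of its vertices and the cone $\{x\ge0\mid\Lambda x=0\}$. The vertices have norm $O(1+|\mu|)$, and the cone has finitely many integral generators. Rounding down the coefficients of those generators gives $\alpha=\alpha'+\alpha''$ in nonnegative integral vectors, with $\Lambda\alpha'=0$ and $|\alpha''|=O(1+|\mu|)$. Finally $a^{\alpha'}$ is $U$--fixed of weight zero, so it is invariant.
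\end{proof}

\begin{theorem}\label{th-bfunction}
Let $\zeta\in(\fa^1_\C)^*$ be dominant with centralizer $L$, and put $\omega=4\rho_Q$. There are a polynomial $b\in Z_L\cap S(\fh^1)$ and a constant $C_0$ such that $(b,\omega)$ is adapted to $\zeta$ and
\[
q_n(\nu)=\prod_{0\le i<n}b(\nu+i\omega)
\]
annihilates the kernel and the cokernel of $\widetilde\eta$ on the $K$--type $\mu$ whenever $n\ge C_0(1+|\mu|)$.
\end{theorem}

\begin{proof}
All the objects are those for $G^1$ tensored with $S(\fa_G)$, so we may assume that $A_G$ is trivial. Identify $\fg$ with its dual. By dominance, every point of the segment $[\zeta,\omega]$ has centralizer $L$.

\emph{Step 1: one $K$--type.} Fix $\mu$, and let $\zeta'\in\fa_\C$ have centralizer $L$. We claim that the kernel and cokernel of $\widetilde\eta$ on $\mu$ are annihilated by some $b\in Z_L$ with $b^\circ(\zeta')\ne0$.

Filter $P$ and $P_Q$ by order and $Z_L$ by degree. Since $Z_L$ has a homogeneous basis over $Z$,
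\[
\gr(Z_L\otimes_ZP)=\C[Y]\otimes F_\tau,\qquad \gr I=\C[\widetilde Y]\otimes F_\tau,
\]
where
\[
Y=\fs_\C\times_{\fh_\C/W}\fh_\C/W_L,\qquad \widetilde Y=K_\C\times_{K_{L,\C}}\fs_{L,\C}.
\]
The map $\gr\widetilde\eta$ is pullback by the morphism $f:\widetilde Y\to Y$ that sends $[k,x]$ to the pair consisting of $\Ad(k)x$ and the image of $x$ in $\fh_\C/W_L$.

Consider the fibers of $\widetilde Y$ and $Y$ over the image of $\zeta'$ in $\fh_\C/W_L$. The first consists of the points $[k,\zeta'+e]$ with $e\in\fs_{L,\C}$ nilpotent. At these points $\widetilde Y\to\fs_\C$ is \'etale, because $\operatorname{ad}(\zeta'+e)$ is invertible on $\fg_\C/\fl_\C$ and exchanges its two Cartan components. The map $\fh_\C/W_L\to\fh_\C/W$ is \'etale at $\zeta'$, since $W_L$ is the stabilizer of $\zeta'$. Hence $f$ is \'etale along the fiber.

The second fiber consists of those $x\in\fs_\C$ whose semisimple part is conjugate to $\zeta'$ under $\operatorname{Int}(\fg_\C)$. By \cite[Theorem 1]{KR} and (W1), it is then conjugate to $\zeta'$ under $K_\C$. The stabilizer of $\zeta'$ in $K_\C$ is the centralizer of $\fa_L$, which is $K_{L,\C}$. Hence $f$ is bijective between the two fibers.

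It follows that $f$ induces an isomorphism between all infinitesimal neighborhoods of these fibers. The $\mu$--components of the two graded modules are finitely generated over $\gr Z_L$, so $\gr\widetilde\eta$ is an isomorphism on them after localization at $\zeta'$. Now $\gr\ker\widetilde\eta$ embeds in $\ker\gr\widetilde\eta$, and $\gr\coker\widetilde\eta$ is a quotient of $\coker\gr\widetilde\eta$. For a finitely generated $Z_L$--module with a good filtration, the support of the graded module is the zero set of the highest parts of the annihilator. The claim follows.

\emph{Step 2: a shift.} Let $e_Q$ span $\bigwedge^{\dim\fn_Q}\fn_Q$. Let $\Phi$ be the space of functions $\phi(g)=\beta(\Ad(g^{-1})e_Q)$, where $\beta$ is a complex quadratic form on $\bigwedge^{\dim\fn_Q}\fg$. It is a finite dimensional $G$--module, and $\phi(lng)=l^{-\omega}\phi(g)$ for $ln\in LN_Q$. On $K$ these functions include the constant $1$ and separate the points of $K_L\backslash K$. By the Stone--Weierstrass theorem they generate the algebra of $K$--finite functions on $K_L\backslash K$.

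Let $\kappa:P_Q\to P_Q\otimes\C_\omega$ be the isomorphism that is the identity on $F_\tau$. As a linear map of $P_Q$ it induces the identity on $\gr P_Q$. It satisfies $\kappa(zx)=z(\cdot+\omega)\kappa(x)$ for $z\in Z_L$. The map $\phi\otimes y\mapsto\phi\cdot\kappa(y)$ is a $(\fg,K)$--homomorphism $\Phi\otimes I\to I$. Define submodules over $Z_L\otimes U(\fg)$ by
\[
I_0=\im\widetilde\eta,\qquad I_{i+1}=\Phi\cdot\kappa(I_i).
\]

Both $\ker\widetilde\eta$ and $I_1$ are finitely generated over $Z_L\otimes U(\fg)$, so they are generated by finitely many $K$--types. Let $\mathfrak b\subset Z_L$ be the ideal of elements that annihilate $\ker\widetilde\eta$ and map $I_1$ into $I_0$. By Step 1, the highest parts of its elements have no common zero on $[\zeta,\omega]$. Choose finitely many of them without a common zero there, and raise them to powers so that their degrees agree. A generic complex linear combination of these has no zero on the segment, since the segment has real dimension one. This gives $b\in\mathfrak b$ with $(b,\omega)$ adapted to $\zeta$.

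From $bI_1\subset I_0$ we obtain $b(\cdot+i\omega)I_{i+1}\subset I_i$ by induction on $i$. Hence $q_nI_n\subset I_0$.

\emph{Step 3: linear growth.} It remains to show that $I[\mu]\subset I_n$ for $n\ge C_0(1+|\mu|)$. Since $\widetilde Y$ is a subbundle of $(K_\C/K_{L,\C})\times\fs_\C$, the algebra $\C[\widetilde Y]$ is generated by $\Phi$ and $\fs^*$. Its invariants under the identity component of $K$ form a finite module over $\gr Z_L$. So Lemma \ref{le-linear} gives, for a suitable $C_0$,
\[
\gr I[\mu]\subset\Phi^n\cdot\gr Z_L\cdot\C[\fs_\C]\otimes F_\tau\subset\gr I_n .
\]
Induction on the filtration degree completes the proof.
\end{proof}

\section{Decomposition along Parabolic Subgroups}\label{sec5}

\noindent
We keep the notation of Theorem \ref{th-bfunction}. Fix $\mu$ and $n\ge C_0(1+|\mu|)$, and put $q=q_n$. For $W_L$--invariant functions set $\tr\psi=\sum_{w\in W_L\backslash W}\psi\circ w$. Given $y\in I[\mu]$, choose $x\in(Z_L\otimes_ZP)[\mu]$ with $\widetilde\eta x=qy$, and define
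\[
t(y)=(\tr\otimes1)(qx)\in P[\mu].
\]
This does not depend on $x$, because $q$ annihilates $\ker\widetilde\eta$. The map $t$ is $Z$--linear and commutes with all endomorphisms of $P$.

Lemma \ref{le-flat}(1) gives $\PW_R^{W_L}=Z_L\otimes_Z\cA_R$. So Proposition \ref{pr-Ktype} for $L$ identifies
\[
\cA_R\otimes_ZI[\mu]=\bigl(\Ind\cE'_{L,R}(P_Q)\bigr)[\mu].
\]
On this space we have the injective Fourier transform $\widehat y(\lambda)(k)=\widehat{y(k)}(\lambda)(e)$, with values in $H_\tau[\mu]$, and hence the norms $\|y\|_s$. Tensoring with $\cA_R$ extends $\eta$ and $t$ to distributions. For $\psi\in\PW_T^{W_L}$ we have
\begin{equation}\label{eq-transfer}
t(\psi\,\eta w)=\tr(\psi q^2)\,w .
\end{equation}

The extended $\eta$ preserves Fourier transforms. So does the map that assigns to $w$ and $k$ the restriction of $kw$ to $\cE(P)^{N_Q}$. The two maps therefore agree. In other words, $\eta$ is the transpose of the Poisson transform $\cP:\Ind\cE_L(P_Q)\to\cE(P)$ for the pairing $\int_K\langle y(k),h(k)\rangle\,dk$.

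\begin{lemma}\label{le-transfer}
There is a constant $C$, depending only on $G$ and $\tau$, such that $\|t(y)\|_s\le C\|q^2y\|_s$ for all $y\in\cA_R\otimes_ZI[\mu]$.
\end{lemma}

\begin{proof}
By continuity it suffices to prove, for generic $\lambda\in i\fa^*$, that
\[
\|\widehat{t(y)}(\lambda)\|\le C\max_{k\in W_\fa}\|\widehat{q^2y}(k\lambda)\| .
\]
For fixed $\lambda$, each coefficient from $\cA_R$ may be replaced by an element of $Z$ with the same values at the finitely many relevant points. So assume $y\in I[\mu]$. Then $t(y)=(\tr\otimes1)x'$, where $x'=qx$ and $\widetilde\eta x'=q^2y$.

For $\xi\in\Hom_M(F_\tau,\sigma)$ let $\xi_\lambda:P\to\pi_{\sigma,\lambda}$ be the map $v\mapsto\xi\circ\widehat v(\lambda)$. By Frobenius reciprocity every homomorphism $P\to\pi_{\sigma,\lambda}$ has this form. For $\nu\in W(\nu_\sigma+\lambda)$ put $\xi_{\lambda,\nu}(z\otimes v)=z(\nu)\xi_\lambda(v)$. Then
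\[
\xi_\lambda(t(y))=\sum_{w\in W_L\backslash W}\xi_{\lambda,\,w(\nu_\sigma+\lambda)}(x').
\]

Consider a nonzero term, with $\nu=w(\nu_\sigma+\lambda)$. Then $q(\nu)\ne0$. Suppose that $z\in Z_L$ vanishes on $\nu_{\sigma'}+\fa^*_\C$ for all $\sigma'$ in $\tau$. Then $z$ annihilates $I$, so $qz$ annihilates $(Z_L\otimes_ZP)[\mu]$, and thus $z(\nu)=0$. Hence, after changing $w$ within its coset, $\nu$ lies in some $\nu_{\sigma'}+\fa_\C^*$. As $\lambda$ is generic, $w$ preserves $\fa$. By (W2) we may take $\nu=\nu_{k\sigma}+k\lambda$ with $k\in N_K(\fa)$.

There is a unitary equivalence $U:\pi_{\sigma,\lambda}\to\pi_{k\sigma,k\lambda}$. We have $U\xi_\lambda=\xi'_{k\lambda}$, where $\xi'$ has the same Hilbert--Schmidt norm as $\xi$. Therefore
\[
U\xi_{\lambda,\nu}(x')=\xi'\circ\widehat{\widetilde\eta x'}(k\lambda)=\xi'\circ\widehat{q^2y}(k\lambda),
\]
which bounds the term as required.
\end{proof}

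We let $p\in Z$ act on $\cE(V)$ through its action on $V$.

\begin{theorem}\label{th-decomposition}
Let $D:P'\to P$ be a homomorphism of standard modules. There is an ideal $J\subset Z^1$ of finite codimension such that the following hold for $p\in J$, the sums being over the proper parabolic subgroups.
\begin{enumerate}
\item If $u\in\cE(\coker D)^{-\omega}$, then $pu=\sum_Q\cP h_Q$ with $h_Q\in\bigl(\Ind\cE_L(\coker D_Q)\bigr)^{-\omega}$.
\item If $u\in\cE(\im D)^{-\omega}\subset\cE(P')^{-\omega}$, then $pu=\sum_Q\cP h_Q$ with $h_Q\in\bigl(\Ind\cE_L(\im D_Q)\bigr)^{-\omega}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply the constructions above to $P\oplus P'$. They respect the two summands and commute with $D$.

\emph{The partition of unity.} To each nonzero $\zeta\in(\fh^1_\C)^*$ we attach an adapted pair. Suppose first that $w\zeta$ is a dominant point of $(\fa^1_\C)^*$ for some $w\in W$. Its centralizer is the Levi factor of a proper parabolic subgroup, and we take $(b^2\circ w,\,w^{-1}\omega)$ with $b$ and $\omega$ from Theorem \ref{th-bfunction}.

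Otherwise no point of $W\zeta$ lies in $\fa^*_\C$. For each $\sigma$ that occurs, choose an affine function $\ell_\sigma\in S(\fh^1)$ that vanishes on $\nu_\sigma+\fa^*_\C$ and whose linear part has no zero on $W\zeta$. Then $b=\prod_{\sigma,w}\ell_\sigma\circ w$ belongs to $Z^1$ and annihilates $P\oplus P'$. We take $(b,\zeta)$.

By compactness of the unit sphere, finitely many of these pairs satisfy the hypothesis of Theorem \ref{th-partition}. Let $J$ be the intersection of $Z^1$ with the ideal given by that theorem.

Fix $p\in J$ and $\epsilon>0$. For each $\mu$ apply Theorem \ref{th-partition} with $n=\lceil C_0(1+|\mu|)\rceil$, where $C_0$ is the largest of the constants involved, and average over $W$. Pairs of the second kind contribute functions divisible by $b$, and these act as zero. Indexing the pairs of the first kind by $j$, we obtain $T$ and $C$, independent of $\mu$, and functions $\psi_{j,\mu}\in\PW_T^{W_{L_j}}$ such that
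\[
|\psi_{j,\mu}q_{j,n}^2|(\nu)\le Ce^{\epsilon|\mu|}(1+|\nu|)^Te^{T|\Re\nu|}
\]
and $\sum_j\tr(\psi_{j,\mu}q_{j,n}^2)$ acts as $p$ on distributions of type $\mu$.

\emph{The operators.} On the $K$--type $\mu$ set $\Theta_j(y)=t_j(\psi_{j,\mu}y)$. By (\ref{eq-transfer}),
\[
\sum_j\Theta_j\eta_j=p .
\]
The map $\Theta_j$ increases the radius of the support by at most $T$. Lemma \ref{le-transfer} gives $\|\Theta_jy\|_{s+T}\le C'e^{\epsilon|\mu|}\|y\|_s$. Let $B$ be a bounded set of distributions for $L_j$. By Lemma \ref{le-bounded}, the elements
\begin{equation}\label{eq-equi}
e^{-2\epsilon|\mu|}\Theta_jy,\qquad \mu\in\widehat K,\quad y\text{ of type }\mu,\quad y(K)\subset B,
\end{equation}
form a bounded set.

The domain of $\Theta_j$ on one $K$--type is a complemented subspace of a finite sum of spaces $\cE'_{L_j}$. Such a space is bornological and reflexive. Hence $\Theta_j$ is continuous, and its transposes are maps
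\[
S_j:\cE(P)[\mu]\to\bigl(\Ind\cE_{L_j}(P_{Q_j})\bigr)[\mu],\qquad\text{with}\quad\sum_j\cP S_j=p,
\]
and likewise for $P'$. Let $\beta$ run through a bounded set of distributions and let $k\in K$. On the $K$--type $\mu$, the functional $h\mapsto\langle\beta,h(k)\rangle$ is represented by a function $y$ with values in $(\dim\mu)^2B$, for a fixed bounded set $B$. So (\ref{eq-equi}) shows that the family $e^{-3\epsilon|\mu|}S_j$, $\mu\in\widehat K$, is equicontinuous.

\emph{The equations.} Since $t_j$ commutes with $D$, it maps $\Ind(\im D_{Q_j})$ into $\im D$ and $\Ind(\ker D_{Q_j})$ into $\ker D$. Since $\psi_{j,\mu}\in Z_{L_j}\otimes_Z\cA_T$, the map $\Theta_j$ sends these two spaces into $\cA_T\cdot\im D$ and $\cA_T\cdot\ker D$ respectively.

A section that vanishes on a submodule $V_1$ of a standard module also annihilates $\cA_T\cdot V_1$. To see this, write $V_1$ as the image of a standard module and use the naturality in Proposition \ref{pr-Ktype}. Consequently, if $u$ vanishes on $\im D$, respectively on $\ker D$, then the values of $S_ju$ vanish on $\im D_{Q_j}$, respectively on $\ker D_{Q_j}$. These are the conditions in (1) and (2).

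\emph{A diagonal argument.} Let $S_j^{(l)}$ be the operators for $\epsilon=1/(4l)$, and let $u=(u_\mu)$ be subexponential. There are $r_1<r_2<\cdots$, tending to infinity, such that for $|\mu|\ge r_l$ the first $l$ seminorms of $S_j^{(l)}u_\mu$ are at most $e^{|\mu|/l}$. Put $h_{j,\mu}=S_j^{(l)}u_\mu$ for $r_l\le|\mu|<r_{l+1}$, and use $l=1$ for smaller $\mu$. Then $h_j$ is subexponential and $pu=\sum_j\cP h_j$.
\end{proof}

\section{The Fundamental Principle}\label{sec6}

\noindent
We first recall what is known for modules of finite length. Part (1) is the vanishing theorem of Kashiwara and Schmid \cite{KS,Ka}. Part (2) is dual to Schmid's identification of the minimal globalization with the analytic vectors; see \cite{S}, \cite[Theorem 2.12]{KS} and \cite{GKKS}. Both reduce at once to the connected semisimple subgroup of $G$, which has the same symmetric space.

\begin{theorem}\label{th-known}
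Suppose $G=G^1$.
\begin{enumerate}
\item If $P_\bullet$ is a resolution of a module of finite length by standard modules, then $\cE(P_\bullet)$ is exact in positive degrees.
\item Let $\pi$ be induced from a finite dimensional $MAN$--module $F$. Then the map that sends $T$ to $v\mapsto\int_K\langle T(k),v(k\,\cdot)\rangle\,dk$ is a continuous surjection $\cB(K,F^*)\to\cE(\pi)$.
\end{enumerate}
\end{theorem}

If $\fn^dF=0$, then $v\mapsto\langle\xi,v(\cdot)\rangle$ is a plane wave of order $d$ for each $\xi\in F^*$. So the map in (2) is a Poisson transform of plane waves.

Call a module \emph{small} if it is annihilated by an ideal of finite codimension in $Z^1$. As a $(\fg^1,K)$--module, a small module is a union of submodules of finite length.

\begin{proposition}\label{pr-extension}
For modules $V'\subset V$, the restriction map $\cE(V)^{-\omega}\to\cE(V')^{-\omega}$ is surjective.
\end{proposition}

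\begin{proof}
For a resolution $P_\bullet$ of $V$ by standard modules, let $H^i(V)$ be the cohomology of $\cE(P_\bullet)^{-\omega}$. These are derived functors, and $H^0(V)=\cE(V)^{-\omega}$. It suffices to prove that $H^i(V)=0$ for all $V$ and all $i\ge1$. We use induction on $\dim G$.

Suppose first that $V$ is small and nonzero. It contains an irreducible $(\fg^1,K)$--module $\pi$, and $\pi\otimes\Hom_{\fg^1,K}(\pi,V)$ embeds in $V$. So $V$ has a finite filtration with quotients $\pi\otimes C$, where $C$ is a finitely generated $S(\fa_G)$--module. Resolve $\pi\otimes C$ by the tensor product of resolutions of $\pi$ and $C$. The corresponding complex of smooth sections is the completed tensor product of two complexes of nuclear Fr\'echet spaces. Both are exact in positive degrees, by Theorem \ref{th-known}(1) and by the Ehrenpreis--Malgrange theorem on $A_G$ \cite[Theorem 7.6.13]{Ho}. By the K\"unneth theorem so is their product. Lemma \ref{le-lift}(1) now gives $H^i(\pi\otimes C)=0$, and hence $H^i(V)=0$.

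Next let $V$ be arbitrary and $i\ge1$. We show that $H^i(V)$ is annihilated by an ideal $J\subset Z^1$ of finite codimension. Let $D:P_i\to P_{i-1}$ be the differential. The cocycles of degree $i$ are the elements $u\in\cE(\im D)^{-\omega}$. By Theorem \ref{th-decomposition}(2), for $p\in J$ we have $pu=\sum\cP h_Q$. By the proposition for $L$ and Lemma \ref{le-lift}(2), $h_Q=D_Q^*f_Q$ with $f_Q$ subexponential. Thus $pu=D^*\sum\cP f_Q$ is a coboundary.Now suppose there is a counterexample $V$. Since $V$ is noetherian, we may assume that all its proper quotients have no higher cohomology. Choose $i\ge1$ with $H^i(V)\ne0$, and let $J$ be as above. Restriction is an isomorphism $H^i(V)\cong H^i(V')$ for every nonzero submodule $V'$. If some $p\in J$ were injective on such a $V'$, then $V'\cong pV'\subset V'$ would show that $p$ acts bijectively on $H^i(V')$. This is impossible, since $p$ acts as zero. So each $p\in J$ has a nonzero kernel in each nonzero submodule. Applying this successively to generators of $J$, we find a nonzero submodule $V'$ annihilated by $J$. It is small, so $H^i(V)\cong H^i(V')=0$, a contradiction.
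\end{proof}

\begin{theorem}[The Fundamental Principle]\label{th-FP}
For every finitely generated $(\fg,K)$--module $V$ there is a $d$ such that the Poisson transform
\[
\cP:\cB(K,\cE_d(V))\longrightarrow\cE(V)^{-\omega}
\]
is surjective. If $V$ is scalar, one can take $d=1$. In particular, every smooth solution is the Poisson transform of a hyperfunction with values in the plane wave solutions.
\end{theorem}

\begin{proof}
Restriction to a submodule commutes with $\cP$ and preserves plane waves of order $d$. So, by Proposition \ref{pr-extension}, the conclusion passes from a module to its submodules, with the same $d$.

\emph{Small modules.} Let $V$ be annihilated by an ideal $J_0\subset Z^1$ of finite codimension. Only finitely many irreducible $(\fg^1,K)$--modules are annihilated by $J_0$. Choose a finite set of $K$--types that meets each of them. Let $\mathcal H$ be the convolution algebra of $K$--finite distributions on $G^1$ supported on $K$, and let $e\in\mathcal H$ be the idempotent of that set.

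The right module $e\mathcal H/J_0e\mathcal H$ has finite length. Let $\pi_0$ be its $K$--finite dual. The space $C=eV$ is finitely generated over $S(\fa_G)$. The rule $v\mapsto(x\mapsto xv)$ defines a homomorphism $V\to\pi_0\otimes C$. Its kernel is a submodule annihilated by $e$, so it is zero. By Casselman's embedding theorem \cite[Ch.~4]{W}, $\pi_0$ embeds in a module $\pi$ as in Theorem \ref{th-known}(2), with $\fn^dF=0$ for some $d$. Thus $V\subset\pi\otimes C$.

By nuclearity $\cE(\pi\otimes C)=\cE_{G^1}(\pi)\widehat\otimes\cE_{A_G}(C)$. Tensoring the surjection of Theorem \ref{th-known}(2) with $\cE_{A_G}(C)$ shows that
\[
\cP:\cB\bigl(K,F^*\otimes\cE_{A_G}(C)\bigr)\to\cE(\pi\otimes C)
\]
is surjective. Now apply the functor $\cF\mapsto\cF^{-\omega}$, which leaves the space on the left unchanged. This proves the theorem for $\pi\otimes C$, and hence for $V$.

\emph{Small scalar modules.} Here we need $d=1$. Let $P_1^1$ be the standard module for $G^1$ with trivial $K$--type, and let $\D\cong S(\fa^1)^{W_\fa}$ be its endomorphism algebra. Both $P_1^1$ and $P_1^1/\fn P_1^1\cong S(\fa^1)$ are free over $\D$; for the first see \cite{KR}. We have $V=P_1^1\otimes_\D C$, where $C$ is a finitely generated $\D\otimes S(\fa_G)$--module annihilated by an ideal $J_1\subset\D$ of finite codimension. With $C_0=(\D/J_1)^*$, the module $C$ embeds in $C_0\otimes C$. So $V$ embeds in $\pi_0\otimes C$, where $\pi_0=P_1^1\otimes_\D C_0$.

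It suffices to show that $\pi_0$ embeds, by the natural map, in the module induced from $\pi_0/\fn\pi_0$. Both modules are exact functors of $C_0$, so we may assume $\dim C_0=1$. Choose the corresponding parameter $\lambda$ with $\Re\lambda$ dominant. By Kostant's theorem \cite{Ko} the spherical vector of $\pi_{1,\lambda}$ is cyclic, and by \cite{KR} the modules $\pi_0$ and $\pi_{1,\lambda}$ have the same $K$--multiplicities. So $\pi_0\to\pi_{1,\lambda}$ is bijective. It factors through the natural map, which is therefore injective.

\emph{The general case.} We use induction on $\dim G$. Write $V=\coker D$, and let $p_1,\dots,p_a$ generate the ideal $J$ of Theorem \ref{th-decomposition}. Let $V_0\subset V$ be the submodule annihilated by $J$. The Artin--Rees lemma gives an $l$ with $V_0\cap J^lV\subset JV_0=0$. Therefore the map
\[
V\to V^{\oplus a}\oplus V/J^lV,\qquad v\mapsto(p_1v,\dots,p_av,[v]),
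\]
is injective. By Proposition \ref{pr-extension}, every $u\in\cE(V)^{-\omega}$ can be written as
\[
u=\sum_{i=1}^ap_iu_i+u_0,\qquad u_i\in\cE(V)^{-\omega},\quad u_0\in\cE(V/J^lV)^{-\omega}.
\]
The module $V/J^lV$ is small, so $u_0$ has the required form.

By Theorem \ref{th-decomposition}(1), each $p_iu_i$ is a sum of terms $\cP h_Q$, with $Q$ proper and $h_Q\in(\Ind\cE_L(V_Q))^{-\omega}$. Choose $d$ so large that the theorem holds with this $d$ for $V/J^lV$ and for each of the finitely many $V_Q$. By Lemma \ref{le-lift}(2), $h_Q$ is obtained by applying the Poisson transform of $L$ to the values of an element of
\[
\bigl(\Ind C(K_L,\cE_{L,d}(V_Q))\bigr)^{-\omega}=\cB(K,\cE_{L,d}(V_Q))\subset\cB(K,\cE_d(V)).
\]
The Poisson transform of that element is $\cP h_Q$, because the integral over $K_L$ is absorbed by the integral over $K$. This proves surjectivity.

If $V$ is scalar, then so are $V/J^lV$ and all the $V_Q$. The induction therefore goes through with $d=1$.
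\end{proof}

\section{Restriction of Paley--Wiener Spaces to Subvarieties}\label{sec7}

\noindent
Let $V$ be a quotient of a standard module $P$, and fix $d$ as in Theorem \ref{th-FP}. For an algebraic set $Y\subset\fa_\C^*$, let $\cM(Y)$ be the Fr\'echet space of complex measures $m$ on $Y$ such that
\[
\int_Y(1+|\lambda|)^Re^{R|\Re\lambda|}\,d|m|(\lambda)<\infty\qquad\text{for all } R.
\]

Apply the Ehrenpreis--Palamodov theorem \cite{E,Pa} to the constant coefficient system (\ref{eq-plane}). It gives finitely many varieties $Y_j$, namely the associated varieties of the $S(\fa)$--module $V/\fn^dV\otimes\C_{-\rho}$, possibly repeated. It also gives solutions $h_{j,\lambda}\in\cE_d(V)$, $\lambda\in Y_j$. On $A$ these have the form $\partial_j(\lambda,\partial_\lambda)a^{\lambda+\rho}$, where $\partial_j$ is a vector of differential operators with polynomial coefficients. The theorem says that
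\[
\bigoplus_j\cM(Y_j)\to\cE_d(V),\qquad(m_j)\mapsto\sum_j\int_{Y_j}h_{j,\lambda}\,dm_j(\lambda),
\]
is a continuous surjection. Theorem \ref{th-FP} and Lemma \ref{le-lift}(1) now give the following.

\begin{corollary}\label{co-integral}
The elements of $\cE(V)^{-\omega}$ are exactly the families $(u_\mu)$ of the form
\[
u_\mu=\sum_j\int_K\int_{Y_j}k^{-1}\cdot h_{j,\lambda}\;dm_{j,\mu}(k,\lambda)\,dk,\qquad (m_{j,\mu})_\mu\in\cB(K,\cM(Y_j)).
\]
In particular, every smooth solution is the sum in $C^\infty$ of such a series $\sum_\mu u_\mu$.
\end{corollary}

For scalar systems this is the formula of the Introduction.

For $w\in\cE'(P)$, define the restriction of its Fourier transform to the characteristic variety by
\[
\res w\,(\lambda,k)=\langle kw,h_{j,\lambda}\rangle,\qquad \lambda\in Y_j,\quad k\in K.
\]
It is a function on the disjoint union of the $Y_j\times K$. We call $w$ \emph{$K$--analytic} if the family $e^{\epsilon|\mu|}w_\mu$ is bounded in $\cE'(P)$ for some $\epsilon>0$. The next theorem says that extensions made separately for each $K$--type, with no control of supports or norms, can be replaced by a single extension.

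\begin{theorem}[Paley--Wiener Theorem on Subvarieties]\label{th-restriction}
Let $F$ be a continuous function on $\bigsqcup_jY_j\times K$, with $K$--isotypic components $F_\mu$. Then $F=\res w$ for some $K$--analytic $w\in\cE'(P)$ if and only if the following two conditions hold.
\begin{enumerate}
\item For each $\mu$ there is a $w_\mu\in\cE'(P)[\mu]$ with $F_\mu=\res w_\mu$.
\item There are $C$, $R$ and $\epsilon>0$ with $|F_\mu(\lambda,k)|\le Ce^{-\epsilon|\mu|}(1+|\lambda|)^Re^{R|\Re\lambda|}$ for all $\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are necessary because bounded subsets of $\cE'(P)$ are equicontinuous.

Conversely, assume (1) and (2). Represent $u\in\cE(V)$ as in Corollary \ref{co-integral}. Then
\[
\langle w_\mu,u\rangle=\sum_j\int_K\int_{Y_j}F_\mu(\lambda,k)\,dm_{j,\mu^*}(k,\lambda)\,dk=O(e^{-\epsilon|\mu|/2}).
\]
By the Banach--Steinhaus theorem, $u\mapsto\sum_\mu e^{\epsilon|\mu|/4}\langle w_\mu,u\rangle$ is a continuous functional on the closed subspace $\cE(V)$ of $\cE(P)$. Extend it to $w'\in\cE'(P)$, and put $w=\sum_\mu e^{-\epsilon|\mu|/4}w'_\mu$. Then $w$ is $K$--analytic, and its component of type $\mu$ agrees with the given $w_\mu$ on $\cE(V)$. Since each $k^{-1}\cdot h_{j,\lambda}$ belongs to $\cE(V)$, we get $\res w=F$.
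\end{proof}

For example, let $Y\subset\fa^*_\C$ be any $W_\fa$--stable algebraic set with no component inside a root hyperplane. Let $V$ be the quotient of $P_1$ by the invariant operators whose eigenvalues vanish on $Y$. The algebra $S(\fa)\otimes_{S(\fa)^{W_\fa}}\C[Y]^{W_\fa}$ is free over a reduced ring and is generically reduced, so it equals $\C[Y]$. Hence no derivatives are needed, and $\res w$ is the ordinary restriction of the Helgason Fourier transform $\widehat w$ to $Y\times K/M$.

\end{document}
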